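\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,bm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Inheritance of Hausdorff dimension]{Simultaneous approximation on analytic manifolds: inheritance of Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a connected analytic submanifold of $\R^n$ and let $\HH$ be its affine hull. We prove that the points with simultaneous approximation exponent at least $\tau$ have the same Hausdorff codimension in $\M$ as in $\HH$, as soon as one of the two codimensions is less than $1/4$. We compute the common value from the rational points near $\HH$. No curvature or diophantine condition is assumed. Under a natural diophantine condition on $\HH$, we also prove the convergence case of the generalized Baker--Schmidt problem on $\M$ for $s>\dim\M-1/4$.
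\end{abstract}
\maketitle

\section{Diophantine approximation on submanifolds of affine subspaces}\label{s1}

Let $|\cdot|$ be the supremum norm and $\|\cdot\|$ the distance to the nearest integer vector. For $\psi:\N\to\R_{\ge0}$ put
$$
\mathscr S_n(\psi):=\{\bm\xi\in\R^n:\|q\bm\xi\|<\psi(q)\text{ for infinitely many }q\in\N\}.
$$
We write $\mathscr S_n(\tau)$ when $\psi(q)=q^{-\tau}$. Then
$$
\mathscr W_n(\tau):=\bigcap_{\tau'<\tau}\mathscr S_n(\tau')
$$
is the set of points whose simultaneous exponent is at least $\tau$. The generalized Baker--Schmidt problem asks for the Hausdorff dimension and measure of these sets on a submanifold $\M\subseteq\R^n$ of dimension $d\ge1$. For $\tau\ge 1/n$ a volume count predicts
\begin{equation}\label{e1.1}
\dim\big(\M\cap\mathscr S_n(\tau)\big)=d-\frac{n\tau-1}{\tau+1}.
\end{equation}

Two classes of manifolds have been studied, by separate methods. The first consists of the non-degenerate manifolds. For planar curves, \eqref{e1.1} holds when $\tau<1$ \cite{BDV,VV}. In general, lower bounds are known in wide ranges \cite{Be,BLVV}. The upper bound was proved for $\tau$ close to $1/n$ by Beresnevich and Yang \cite{BY} and by Schindler, Srivastava and Technau \cite{SST}; for curves, the interval in \cite{SST} has length about $1/(2n^3)$. More is known for Veronese curves, see \cite{BS} and the references there.

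The second class consists of the affine subspaces. Huang and Liu \cite{HL} proved the convergence case under a multiplicative diophantine condition. Huang \cite{H2} replaced it by a condition on the ordinary exponent, and asked what the dimension is when that condition fails.

A general analytic manifold belongs to neither class, but it is non-degenerate inside its affine hull. Kleinbock \cite{Kl} showed that it inherits extremality from the hull, and Zhang \cite{Zh} showed that it inherits the almost sure value of the simultaneous exponent. These theorems concern almost every point. We prove an inheritance theorem for the Hausdorff dimension of the exceptional sets.

From now on $\M$ is a connected real analytic submanifold, and its affine hull $\HH$ has dimension $\ell=n-m$. After permuting the coordinates,
$$
\HH=\{(\bm x,(1,\bm x)\bm A):\bm x\in\R^\ell\},\qquad \bm A\in\R^{(\ell+1)\times m}.
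$$
The case $m=0$ is allowed. Let
$$
\cP(Q,\delta):=\{\bm a\in\Z^{\ell+1}:|\bm a|\le Q,\ \|\bm a\bm A\|\le\delta\},\qquad \cN(Q,\delta):=\#\cP(Q,\delta).
$$
Given $\tau\ge1/n$, call $\sigma\ge0$ \emph{admissible} if for every $\eta>0$ there are arbitrarily large $Q$, and $\delta\in[Q^{-\tau-\eta},Q^{-\tau+\eta}]$, such that
\begin{align}
\max_{\bm a\in\cP(Q,\delta)}|\bm a\cdot\bm u|&\ge Q^{1-\eta}|\bm u|&&\text{for all }\bm u\in\R^{\ell+1},\label{e1.2}\\
\cN(\rho Q,\delta)&\le Q^\eta\rho^{\ell-\sigma}\cN(Q,\delta)&&\text{for all }Q^{-1-\tau}\le\rho\le1.\label{e1.3}
\end{align}
These conditions say that $\cP(Q,\delta)$ is neither confined near a hyperplane nor concentrated in small balls. Let $\kappa_\HH(\tau)\in[0,\infty]$ be the infimum of the admissible $\sigma$.

\begin{thm}\label{t1}
For every connected analytic submanifold $\M\subseteq\R^n$ of dimension $d\ge1$ and every $\tau\ge1/n$,
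$$
\min\Big\{d-\dim\big(\M\cap\mathscr W_n(\tau)\big),\frac14\Big\}=\min\Big\{\kappa_\HH(\tau),\frac14\Big\}.
$$
In particular, if $\mathscr W_n(\tau)$ has codimension less than $1/4$ in one of $\M$ and $\HH$, then it has the same codimension in the other.
\end{thm}

Here $\dim\emptyset=0$. The second assertion follows by applying the first to both $\M$ and $\HH$. The matrix $\bm A$ is arbitrary, and may for instance be Liouville. The left side is monotonic in $\tau$, and $\mathscr W_n(\tau')\subseteq\mathscr S_n(\tau)\subseteq\mathscr W_n(\tau)$ for $\tau'>\tau$. Hence $\mathscr W_n(\tau)$ can be replaced by $\mathscr S_n(\tau)$ for all but countably many $\tau$.

Some restriction on the codimension is necessary. For $\tau>1$ the circle $x^2+y^2=3$ does not meet $\mathscr W_2(\tau)$, whose codimension in $\R^2$ tends to $1/2$ as $\tau\to1$. So $1/4$ cannot be replaced by a constant larger than $1/2$. We do not know whether it can be replaced by $1/2$.

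Let $\omega(\bm A)$ be the supremum of the $\omega$ for which $\|\bm j\bm A^\intercal\|<|\bm j|^{-\omega}$ has infinitely many solutions $\bm j\in\Z^m$, with $\omega(\bm A)=0$ if $m=0$.

\begin{cor}\label{c2}
If $\frac1n\le\tau<\frac5{4n-1}$ and $\omega(\bm A)<1/\tau$, then \eqref{e1.1} holds.
\end{cor}

This interval has length greater than $1/(4n)$, whatever the order of non-degeneracy of $\M$ in $\HH$. The upper bound in Corollary \ref{c2} has the following refinement.

\begin{thm}\label{t3}
Let $d-\frac14<s\le d$ and suppose that $\omega(\bm A)<\frac{n-d+s}{d+1-s}$. If $\psi$ is non-increasing and $\sum_{q\ge1}\psi(q)^{n-d+s}q^{d-s}<\infty$, then
$$
\mathcal H^s\big(\M\cap\mathscr S_n(\psi)\big)=0.
$$
\end{thm}

In this range of $s$, Theorem \ref{t3} extends \cite[Theorem 3]{HL} from affine subspaces to all analytic manifolds. For $s=d$ it shows that $\M$ is of Khintchine type for convergence when $\omega(\bm A)<n$. This threshold is best possible, since every point of $\HH$ is very well approximable when $\omega(\bm A)>n$; see \cite{H2}. We do not treat the divergence case for Hausdorff measures.

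The main difficulty is that $\cP(Q,\delta)$ may cluster at many scales, so that it cannot be compared with Lebesgue measure. We instead follow one point of a curve through all scales. At most scales the lattice point count in a box attached to the point changes in a predictable way. Each remaining scale confines the point to very few subintervals, and so costs Hausdorff dimension.

Several ingredients have precedents. Dual vectors are separated according to the size of a derivative in \cite{BKM,BY,SST}. Passing back and forth between a counting problem and its dual is central to \cite{H1}. Boxes adapted to the osculating flag are used in \cite{GGO}. Computing a dimension by recording the scales at which a point is free is in the spirit of \cite{DFSU}. The proofs below rely only on classical geometry of numbers and on the slicing theorems for Hausdorff dimension.

We use the symbols $\ll$, $\asymp$ and $O(\cdot)$ in their usual sense.

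\section{Lattice points in osculating boxes}\label{s2}

The two theorems of this section are proved in \S\ref{s4}. Fix a smooth curve $\gamma:[-1,2]\to\R^{\ell+1}$ with
\begin{equation}\label{e2.1}
\det\big(\gamma(x),\gamma'(x),\dots,\gamma^{(\ell)}(x)\big)\ne0\quad\text{for all }x.
\end{equation}
For $v,P\in\R^{\ell+1}$ define coordinates by
$$
v=\sum_{i=0}^\ell v_i(x)\gamma^{(i)}(x),\qquad P_i(x)=P\cdot\gamma^{(i)}(x).
$$
Then $P\cdot v=\sum_iP_i(x)v_i(x)$, and $P_i$ is the $i$-th derivative of $P_0$.

Let $\Lambda$ be any lattice in $\R^{\ell+1}\times\R^m$ and $\Lambda^*$ its dual. Let $J$ be an integer which is large in terms of $\gamma$ and the other fixed parameters, independently of $\Lambda$. Put
$$
R=2^J,\qquad K=2\ell+2.
$$
A \emph{primal vector} is a point $(v,v')\in\Lambda$ with $|v'|\le1$. A \emph{dual vector} is a point $(P,P')\in\Lambda^*$ with $|P'|\le R^{-2K}$. We usually denote them by $v$ and $P$, but always count them as lattice points. For $w=(w_0,\dots,w_\ell)\in\R^{\ell+1}$ let
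\begin{align*}
\cF_x(w)&:=\{\text{primal }v:|v_i(x)|\le R^{-w_i}\text{ for all }i\},&F_x(w)&:=\log_R\#\cF_x(w),\\
\cD_x(w)&:=\{\text{dual }P:|P_i(x)|\le R^{w_i}\text{ for all }i\},&D_x(w)&:=\log_R\#\cD_x(w).
\end{align*}
We abbreviate $w=(a,y,b,\dots,b)$ to $(a,y,b)$; when $\ell=1$ the entry $b$ is ignored. Also let
$$
D(r):=\log_R\#\{\text{dual }P:|P|\le R^r\}.
$$
Multiplicative constants may depend on $\gamma$, but never on $\Lambda$, $J$ or $x$. Such a constant contributes only $O(1/J)$ to a logarithm to the base $R$. For this reason the error terms in our inequalities between logarithms do not depend on $\gamma$.

Let $t\ge K$ be an integer. We call $x$ \emph{$t$-special} if there exist $j\in\{1,\dots,\ell\}$, a vector $w\in\Z^{\ell+1}$ with $|w|\le10J$, and points $(v,v')\in\Lambda$, $(P,P')\in\Lambda^*$ with $|v'||P'|\le R^{-2K}$, such that
\begin{enumerate}
\item[(S1)] $w_{i+1}-w_i=t$ for $i<j$, and $0\le w_{i+1}-w_i\le t$ for $i\ge j$;
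\item[(S2)] $R^{w_j-1}<|P_j(x)|\le R^{w_j}$, and $|P_i(x)|\le R^{w_i-K}$ for $i\ne j$;
\item[(S3)] $|v_i(x)|\le R^{-w_i-1}$ for all $i$, and $|v_i(x)|>R^{-w_i-\ell-1}$ for some $i<j$.
\end{enumerate}
Let $N_x(t)$ be the number of integers $k$ with $K\le k<t$ for which $x$ is $k$-special. It does not change when the factor $\R^m$ is rescaled.

\begin{thm}\label{t4}
\leavevmode
\begin{enumerate}[(a)]
\item The $t$-special points in an interval of length $R^{-t}$ can be covered by $J^{O(1)}$ intervals of length $R^{-t-1}$.
\item Fix $0<\sigma<1$ and $\eta>0$. The set of $x$ such that $N_x(t)>\sigma t+\eta J$ for some integer $t\in[0,J]$ can be covered by intervals $I$ with $\sum|I|^{1-\sigma}\le R^{-\eta J/2}$.
\end{enumerate}
\end{thm}

Our main estimate bounds the number of dual vectors in a box at a point with few special scales.

\begin{thm}\label{t5}
Let $0<\sigma<1/2$ and $E\ge1$. Let $0\le a\le y\le b\le2J$ be integers with $b\le2y-a$. Suppose that $N_x(t)\le\sigma t+E$ for all integers $t\in[0,y-a]$, and put
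$$
G(r):=D(r)-\big(\tfrac32-\sigma\big)(r-a).
$$
\begin{enumerate}[(a)]
\item If $b=2y-a$ and some $P\in\cD_x(a,y,b)$ has $|P|\ge R^{b-E}$, then
$$
D_x(a,y,b)\le G(b)+N_x(y-a)+O(E).
$$
\item If $b\le J$ and some $v\in\cF_x(a,y,b)$ has $|v_0(x)|>R^{-a-1}$, then
\begin{equation}\label{e2.2}
D_x(a,y,b)\le\max_{r\in\Z\cap[a,b]}G(r)+N_x(y-a)+O(E).
\end{equation}
Moreover, for every integer $y'$ with $(a+b)/2\le y'\le y$,
\begin{equation}\label{e2.3}
D_x(a,y,b)\le D_x(a,y',b)+N_x(y-a)-N_x(y'-a)+O(1).
\end{equation}
\end{enumerate}
\end{thm}

\section{Lattice points near the cone over a curve}\label{s3}

The next two theorems, proved in \S\ref{s5}, are approximate converses of each other. They show that many of the lines $\R\gamma(x)$ pass close to a primal vector exactly when $D(r)$ grows slowly. This last condition does not involve $\gamma$, which is the reason for inheritance.

\begin{thm}\label{t6}
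Fix $0<\sigma<1/4$ and let $E\ge1$. Suppose that $N_x(t)\le\sigma t+E$ for all integers $t\in[0,J]$, and that some $v\in\cF_x(0,J,J)$ has $|v_0(x)|>R^{-1}$. Then the following hold, with implied constants depending only on $n$ and $\sigma$.
\begin{enumerate}[(a)]
\item $D(r)\le D(0)+(1+\sigma)r+O(E)$ for $0\le r\le J$.
\item If $(P,P')\in\Lambda^*$ satisfies
$$
|P'|\le1,\quad|P|\le R^{J+E},\quad|P_0(x)|\le R^E,\quad|P_1(x)|\le R^E|P|^{1/2},
$$
then $|P|\le R^{O(E)}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{t7}
Fix $0<\sigma<1/4$ and $0<s<1-\sigma$. There is a constant $\Theta$ with the following property. Suppose that
\begin{gather}
\text{no dual vector satisfies }R^{-\Theta}\le|P|\le R^\Theta,\label{e3.1}\\
D(r)\le D(0)+(1+\sigma)r\quad\text{for }0\le r\le J.\label{e3.2}
\end{gather}
Then every closed interval $I\subseteq[0,1]$ with $|I|\ge1/R$ carries a probability measure $\mu$, whose density is a step function, such that
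\begin{equation}\label{e3.3}
\mu(U)\le\frac{|U\cap I|}{|I|}+\frac{|U|^s}R\quad\text{for every interval }U,
\end{equation}
and such that for every $x$ in the support of $\mu$ there are $(v,v')\in\Lambda$ and $q\in[1,R^\Theta]$ with
\begin{equation}\label{e3.4}
|v-q\gamma(x)|\le R^{\Theta-J},\qquad|v'|\le R^\Theta.
\end{equation}
\end{thm}

\section{Proof of Theorems \ref{t4} and \ref{t5}}\label{s4}

We begin with standard facts from the geometry of numbers.

\begin{lem}\label{l1}
Let $\Gamma$ be a lattice in $\R^{n+1}$. Let $B,B'$ be convex bodies symmetric about the origin, and $B^\circ$ the polar body of $B$. With constants depending only on $n$:
\begin{enumerate}[(i)]
\item if $B\subseteq B'$, then $\#(\Gamma\cap B')\ll\frac{\vol B'}{\vol B}\#(\Gamma\cap B)$;
\item $\#(\Gamma\cap B)\asymp\frac{\vol B}{\det\Gamma}\#(\Gamma^*\cap B^\circ)$;
\item if $|\xi\cdot z|\le1$ for all $\xi\in\Gamma^*\cap B^\circ$, then $z\in\Gamma+CB$, where $C=C(n)\ge1$;
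\item $\#(\Gamma\cap B)\,\#(\Gamma\cap B')\ll\#(\Gamma\cap B\cap B')\,\#(\Gamma\cap(B+B'))$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), cover $B'$ by $O(\vol B'/\vol B)$ translates of $\frac12B$ and take differences within each translate. For (iv), the fibres of the addition map have at most $\#(\Gamma\cap2B\cap2B')$ elements, and (i) applies.

Let $\lambda_i$ be the successive minima of $B$. By Minkowski's second theorem (see \cite[Chapter VIII]{Ca}), $\prod\lambda_i\asymp\det\Gamma/\vol B$, and $\Gamma$ has a basis $(e_i)$ with $\|\sum c_ie_i\|_B\asymp\max|c_i|\lambda_i$ for real $c_i$. The dual basis then satisfies $\|\sum c_ie_i^*\|_{B^\circ}\asymp\max|c_i|/\lambda_i$. So the two counts in (ii) are $\asymp\prod\max(1,\lambda_i^{-1})$ and $\asymp\prod\max(1,\lambda_i)$, which proves (ii).

For (iii) write $z=\sum z_ie_i$. If $\lambda_i$ is large, then $ke_i^*\in B^\circ$ for an integer $k\asymp\lambda_i$, so $|z_i|\ll1/\lambda_i$. Hence rounding every $z_i$ to the nearest integer moves $z$ by $O(1)$ in the norm $\|\cdot\|_B$.
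\end{proof}

By (i), changing $w$ to $\tilde w$ changes $F_x$ and $D_x$ by at most $\sum|w_i-\tilde w_i|+O(1/J)$. Also $D_x(r,\dots,r)=D(r)+O(1)$, and rescaling $\R^m$ by $R^{O(1)}$ changes all these functions by $O(1)$. We use these facts without comment. By (ii),
\begin{equation}\label{e4.1}
D_x(w)=F_x(w)+\sum_iw_i+\log_R\det\Lambda+O(1).
\end{equation}

\subsection{Proof of Theorem \ref{t4}}
(a) There are $J^{O(1)}$ choices of $(j,w)$; fix one. Among the special points of this type in the interval, and their witnesses, choose $x_0$ and $(v,v')$ with $|v'|$ minimal. Let $x$ be any special point of the same type in the interval, with dual witness $(P,P')$. By minimality, $|v'||P'|\le R^{-2K}$.

Write $x_0-x=\theta R^{-t}$ with $|\theta|\le1$. By Taylor's formula,
$$
P_i(x_0)=\sum_{k=i}^\ell P_k(x)\frac{(\theta R^{-t})^{k-i}}{(k-i)!}+O\big(R^{w_\ell-(\ell+1-i)t}\big).
$$
Put $p=R^{-w_j}P_j(x)$, so that $R^{-1}<|p|\le1$. By (S1), (S2) and $t\ge K$, the number $R^{-w_i}P_i(x_0)$ equals $p\theta^{j-i}/(j-i)!+O(R^{-K})$ for $i\le j$, and is $O(R^{-K})$ for $i>j$. Therefore
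$$
P\cdot v=p\,g(\theta)+O(R^{-K}),\qquad g(\theta):=\sum_{i\le j}R^{w_i}v_i(x_0)\frac{\theta^{j-i}}{(j-i)!}.
$$
By (S3) the integer $P\cdot v+P'\cdot v'$ is $O(1/R)$, so it vanishes. Hence $|g(\theta)|\ll R^{1-K}$.

The polynomial $g$ does not depend on $x$, has degree at most $\ell$, and its largest coefficient has size $H\gg R^{-\ell-1}$. For $|\theta|\le1$ we have $|g(\theta)|\gg H\prod_\zeta\min(1,|\theta-\zeta|)$, where $\zeta$ runs over the complex roots. Since $R^{1-K}/H\ll R^{-\ell}$, the number $\theta$ lies within $O(1/R)$ of a root. This proves (a).

(b) Fix $t$ and a set $S$ of integers in $[K,t)$ with $\#S>\sigma t+\eta J$. Subdivide $[-1,2]$ repeatedly by the factor $R$, and use (a) at the scales in $S$. The points that are $k$-special for all $k\in S$ are then covered by $J^{O(J)}R^{t-\#S}$ intervals of length $R^{-t}$. These contribute at most $J^{O(J)}R^{-\eta J}$ to the sum. There are at most $J2^J$ choices of $(t,S)$, and $J^{O(J)}=R^{O(\log J)}$. \qed

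\subsection{Proof of Theorem \ref{t5}(a)}
We omit the point $x$ from coordinates and from $N_x$, and put $t=y-a$. Let $u_0=a$. For $1\le i\le\ell$ let $u_i$ be the least integer $\ge a$ such that $|P_i|\le R^{u_i}$ for all $P\in\cD_x(a,y,b)$. By hypothesis $r:=\max u_i$ satisfies $b-O(E)\le r\le b$.

Let $W$ be the least concave non-decreasing sequence with $W\ge u$. The sequence $(a,y,b,\dots,b)$ is concave and non-decreasing, so it majorizes $W$. Hence
$$
W_0=a,\qquad W_\ell=r,\qquad D_x(W)=D_x(a,y,b).
$$
The slopes $t_j=W_j-W_{j-1}$ satisfy $t\ge t_1\ge\dots\ge t_\ell\ge t_{\ell+1}:=0$. For $k\ge0$ let $W(k)$ be the sequence with last entry $r$ and slopes $\min(t_j,k)$. Thus $W(0)=(r,\dots,r)$ and $W(t_1)=W$. We claim that for $1\le j\le\ell$,
\begin{equation}\label{e4.2}
F_x(W(t_j))\le F_x(W(t_{j+1}))+\frac{j(j+1)}2\big(N(t_j)-N(t_{j+1})\big)+O(1).
\end{equation}

We may assume $t_j>t_{j+1}$. By minimality of $W$ we then have $W_j=u_j>a$. So some $P\in\cD_x(W)$ satisfies $R^{u_j-1}<|P_j|\le R^{u_j}$. For an integer $k$ define
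$$
w_i(k)=\begin{cases}u_j-(j-i)k,&i\le j,\\ \lceil W_i\rceil+K,&i>j,\end{cases}
\qquad
\tilde w_i(k)=\begin{cases}w_i(k)+\ell+1,&i<j,\\ w_i(k)+1,&i\ge j.\end{cases}
$$
For $t_{j+1}\le k\le t_j$ both vectors are $W(k)+O(1)$.

Let $t_{j+1}+K+1\le k\le t_j-K$. Then $w(k)$ satisfies (S1) at the scale $k$. The vector $P$ satisfies (S2), because $W_i\le u_j-(j-i)t_j\le w_i(k)-K$ for $i<j$. Any element of $\cF_x(\tilde w(k+1))\setminus\cF_x(\tilde w(k))$ satisfies (S3). So these two sets coincide unless $x$ is $k$-special. In that case $F_x$ increases by at most $j(j+1)/2+O(1/J)$. Summing over the $O(J)$ values of $k$ gives \eqref{e4.2}.

Adding the inequalities \eqref{e4.2} yields
$$
F_x(W)\le F_x(r,\dots,r)+\sum_jjN(t_j)+O(1).
$$
Since $\sum_i(r-W_i)=\sum_jjt_j$, it follows from \eqref{e4.1} that
$$
D_x(a,y,b)\le D(b)-\sum_{j=1}^\ell j\big(t_j-N(t_j)\big)+O(1).
$$
Finally $\sum_{j\ge2}t_j=2t-t_1-O(E)$, and so
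\begin{align*}
\sum_{j=1}^\ell j\big(t_j-N(t_j)\big)&\ge t_1-N(t)+2(1-\sigma)(2t-t_1)-O(E)\\
&\ge(3-2\sigma)t-N(t)-O(E).
\end{align*}
The last step uses $t_1\le t$ and $2(1-\sigma)\ge1$. As $b-a=2t$, this proves (a). \qed

\subsection{Proof of Theorem \ref{t5}(b)}
Keep the notation $t=y-a$. For integers $0\le k\le t$ put
$$
b_k=\min(a+2k,b),\qquad\cD_k=\cD_x(a-1,\,a+k-1,\,b_k-2K).
$$
We claim that
\begin{equation}\label{e4.3}
\begin{gathered}
\text{if $K\le k\le t-2K$ and $x$ is not $k$-special,}\\
\text{then $|P_1|\le R^{a+k-2}$ for all $P\in\cD_k$.}
\end{gathered}
\end{equation}
Indeed, let $P\in\cD_k$ and let $v$ be the given primal vector. Then $P\cdot v+P'\cdot v'=P_0v_0+O(R^{-2K})$ is an integer of size $O(1/R)$, so it vanishes. Hence $|P_0|\ll R^{a+1-2K}$, and in particular $|P_0|\le R^{a-1-K}$. If $|P_1|>R^{a+k-2}$, then (S1)--(S3) hold with $j=1$ and $w=(a-1,a+k-1,b_k-1)$. This proves \eqref{e4.3}.

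For $k\ge y'-a$ we have $b_k=b$. In this range \eqref{e4.3} shows that $\cD_k$ can grow only at the special scales and at $O(1)$ other scales. Each time it grows by a factor $O(R)$. This gives \eqref{e2.3}.

To prove \eqref{e2.2}, let $k_0$ be the largest $k\in[1,t]$ such that some $P\in\cD_k$ has $|P_i|>R^{b_{k-1}-2K}$ for some $i\ge2$. Put $k_0=0$ if there is no such $k$. For $k>k_0$, the sets $\cD_k$ and $\cD_{k-1}$ can differ only through the bound on $P_1$. So the same argument gives
$$
D_x(a,y,b)\le\log_R\#\cD_{k_0}+N(t)-N(k_0)+O(1).
$$
If $k_0=0$, then $\log_R\#\cD_0\le G(a)+O(1)$. If $k_0>0$, then $a+2k_0\le b+1$, and part (a) applies to $(a,a+k_0,a+2k_0)$ with $E+O(1)$ in place of $E$. It gives
$$
\log_R\#\cD_{k_0}\le G(b_{k_0})+N(k_0)+O(E).
$$
In both cases \eqref{e2.2} follows. \qed

\section{Proof of Theorems \ref{t6} and \ref{t7}}\label{s5}

\subsection{Proof of Theorem \ref{t6}}
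(a) Let $r_0$ maximize $G(r)=D(r)-(\frac32-\sigma)r$ over the integers in $[0,J]$. For an integer $b\in[0,J]$, \eqref{e2.2} gives
$$
D(b)\le b+D_x(0,b,b)+O(1)\le(1+\sigma)b+G(r_0)+O(E).
$$
Taking $b=r_0$ we find $(\frac12-2\sigma)r_0\ll E$. Since $\sigma<1/4$, this means $r_0\ll E$. So $G(r_0)\le D(0)+O(E)$, and (a) follows.

(b) We may assume $|P|\ge1$ and $E\le J/10$. Put
$$
y=\big\lfloor\tfrac12\min(J,\log_R|P|)\big\rfloor,\qquad a=\lceil4E\rceil.
$$
Rescale $\R^m$ by $R^{2K}$, so that $P$ becomes a dual vector. This leaves $N_x$ unchanged and alters the counting functions by $O(1)$. Now $P\in\cD_x(a,a+y,a+2y)$ and $|P|\ge R^{2y}$. Theorem \ref{t5}(a), with $a$ in place of $E$, gives for the original lattice
$$
D_x(0,y,2y)\le D(2y)-(3-2\sigma)y+N_x(y)+O(E).
$$
On the other hand, by \eqref{e2.3},
\begin{align*}
D(2y)&\le2y+D_x(0,2y,2y)+O(1)\\
&\le2y+D_x(0,y,2y)+N_x(2y)-N_x(y)+O(1).
\end{align*}
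Adding these, $(1-2\sigma)y\le N_x(2y)+O(E)\le2\sigma y+O(E)$. Hence $y\ll E$, and so $|P|\le R^{O(E)}$. \qed

\subsection{Proof of Theorem \ref{t7}}
Let $C$ be the constant of Lemma \ref{l1}(iii). We choose large integers $T<L<\Theta$, in this order. The terms $O(1)$ below may depend on $n,\sigma,T$, but not on $L$ or $\Theta$.

We construct a tree of points with levels $t=T,\dots,J$. Divide $I$ into equal cells of length between $10CR^{-T}$ and $20CR^{-T}$. Their midpoints form level $T$. A point $x$ of level $t=L+y$ with $y\ge0$ will carry a vector $v\in\R^{\ell+1}$ such that
\begin{equation}\label{e5.1}
|v_0(x)-R^L|\le C(y+1),\quad|v_1(x)|\le CR^{-y},\quad|v_i(x)|\le CR^{-2y}\ \ (i\ge2),
\end{equation}
and such that some $(u,u')\in\Lambda$ satisfies
\begin{equation}\label{e5.2}
|u-v|\le C(y+1)R^{-J},\qquad|u'|\le C(y+1)R^{2K}.
\end{equation}
To such a point we attach the set
$$
\mathcal E:=\{P\in\cD_x(1,y+2,2y+3):|P|\le R^J\}.
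$$
Call $x$ \emph{forced} if some $P\in\mathcal E$ has $|P_1(x)|>R^{y-1}$, and \emph{free} otherwise. All points of level less than $L$ are free.

Let $x$ have level $t<J$. If $x$ is forced, its only child is $x+v_1(x)/v_0(x)$. If $x$ is free, its children are the points of $x+10CR^{-t-1}\Z$ that lie within $R^{-t}$ of $x$ and at distance more than $4CR^{-t-1}$ from every $t$-special point. By Theorem \ref{t4}(a), a free point has at least $R/(10C)$ children.

At level $J$ we replace each point by the closed interval of length $R^{-J}$ centred at it. A child is within $2CR^{-t}$ of its parent. So all descendants of a point of level $t$, including the final intervals, lie within $3CR^{-t}$ of it. In particular, the descendants of a free point of level $t$ are not $t$-special.

Along a branch, let $f(t)$ be the number of forced points of level less than $t$. We prove by induction that the construction can be continued, that
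\begin{equation}\label{e5.3}
f(t)\le\sigma t,
\end{equation}
and that at level $t=L+y$,
\begin{equation}\label{e5.4}
|P|\le R^{2y-2}\quad\text{for all }P\in\mathcal E.
\end{equation}

\emph{Step 1: the start.} Let $B_y(x)$ be the convex body of points $(e+\tilde e,e')$ with
$$
|e_0(x)|\le1,\quad|e_1(x)|\le R^{-y},\quad|e_i(x)|\le R^{-2y}\ (i\ge2),\quad|\tilde e|\le R^{-J},\quad|e'|\le R^{2K}.
$$
Every point of $\Lambda^*\cap B_y(x)^\circ$ is a dual vector in $\cD_x(0,y,2y)$ with $|P|\le R^J$. For $y=0$, \eqref{e3.1} forces $|P|<R^{-\Theta}$. So Lemma \ref{l1}(iii) applies to $(R^L\gamma(x),0)$ and gives \eqref{e5.1} and \eqref{e5.2} at level $L$. Also $f(t)=0$ for $t\le L$.

Now let $x$ have level $t=L+y<J$. Assume \eqref{e5.3} up to level $t$, and \eqref{e5.4} at the earlier levels. Then
$$
N_x(k)\le T+f(k)\le\sigma k+T\qquad(k\le t),
$$
so Theorem \ref{t5} is available with $E=T$. Put $b=\min(2y,J)$.

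\emph{Step 2: forced points produce dual vectors.} We show that
\begin{equation}\label{e5.5}
D_x(0,y,b)\ge D(0)+f(t)-O(1).
\end{equation}
Take a forced ancestor of level $L+k$, and a vector $P$ that makes it forced. This ancestor is within $O(R^{-L-k})$ of $x$, and $|P|\le R^{\min(2k-2,J)}$ by \eqref{e5.4}. By Taylor's formula,
$$
|P_0(x)|\ll R,\qquad\tfrac12R^{k-1}\le|P_1(x)|\le2R^{k+2}.
$$
Multiplying by an integer of size $O(R^3)$, we obtain a point $P^{[k]}$ of $\Lambda^*$ with $2R^{k+2}\le P^{[k]}_1(x)\le4R^{k+2}$.

Consider the sums $\sum_kc_kP^{[k]}$ over the forced ancestors, with integers $0\le c_k<R/4$. Their coordinates of index $1$ differ pairwise by at least $R^2/2$. Adding arbitrary dual vectors with $|P|\le1$, we get $(R/4)^{f(t)}R^{D(0)}$ distinct points of $\Lambda^*$. They all lie in a dilate by $R^{O(1)}$ of the body that defines $\cD_x(0,y,b)$. Since $4^J=R^2$, \eqref{e5.5} follows.

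\emph{Step 3: proof of \eqref{e5.3} at level $t+1$.} Let $r$ be the least integer in $[y,b]$ with $\cD_x(0,y,r)=\cD_x(0,y,b)$. Let $a$ be the largest integer in $[0,2y-r]$ with $\cF_x(a,y,r)=\cF_x(0,y,r)$. By \eqref{e4.1},
$$
D_x(0,y,b)=D_x(a,y,r)-a+O(1).
$$
If $a<2y-r$, then Theorem \ref{t5}(b) applies to $(a,y,r)$, by maximality of $a$. If $a=2y-r$ and $r>y$, then Theorem \ref{t5}(a) applies, by minimality of $r$. Otherwise $a=y=r$ and $D_x(a,y,r)=D(a)+O(1)$. In every case there is $r'\in[a,r]$ with
\begin{align*}
D_x(a,y,r)&\le D(r')-\big(\tfrac32-\sigma\big)(r'-a)+\sigma(y-a)+O(1)\\
&\le D(0)+a+\sigma y+O(1).
\end{align*}
Here we used \eqref{e3.2} and $1+\sigma<\frac32-\sigma$. Together with \eqref{e5.5} this gives $f(t+1)\le\sigma y+O(1)$, which is at most $\sigma(t+1)$ if $L$ is large enough.

\emph{Step 4: proof of \eqref{e5.4} at level $t$.} Suppose that $P\in\mathcal E$ has $|P|>R^{2y-2}$. Then $2y\le J+2$. Theorem \ref{t5}(a) applies to $(1,y+2,2y+3)$, and with \eqref{e3.2} it gives
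$$
D_x(0,y,b)\le D(0)+2(1+\sigma)y-(3-2\sigma)y+f(t)+O(1).
$$
By \eqref{e5.5}, $(1-4\sigma)y=O(1)$. Thus $R^{-2}<|P|\le R^{O(1)}$, which contradicts \eqref{e3.1} if $\Theta$ is large enough.

\emph{Step 5: the vector carried by a child.} Let $x+h$ be a child of $x$, so that $|h|\ll R^{-L-y}$. By \eqref{e5.1},
$$
z:=v_0(x)\gamma(x+h)-v=\beta\gamma'(x)+O(R^{-2y}),\qquad\beta:=v_0(x)h-v_1(x).
$$
Here $\beta=0$ if $x$ is forced, and $|\beta|\ll R^{-y}$ if $x$ is free. In both cases \eqref{e5.4} gives $|P\cdot z|\ll1/R$ for all $P\in\mathcal E$.

By Taylor's formula, $\Lambda^*\cap B_{y+1}(x+h)^\circ\subseteq\mathcal E$. So Lemma \ref{l1}(iii) provides a point $(z+e+\tilde e,e')\in\Lambda$, where $e,\tilde e,e'$ obey the bounds defining $B_{y+1}(x+h)$ multiplied by $C$. The vector
$$
v+z+e=v_0(x)\gamma(x+h)+e
$$
satisfies \eqref{e5.1} and \eqref{e5.2} at $x+h$, with $y+1$ in place of $y$. This completes the induction. At level $J$, \eqref{e5.1} and \eqref{e5.2} give \eqref{e3.4} on all the final intervals, if $\Theta$ is large enough.

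\emph{Step 6: the measure.} Give the cells equal mass, divide the mass of each point equally among its children, and spread it uniformly over the final intervals. By \eqref{e5.3}, a point of level $t$ has mass at most
$$
20CR^{1-T}(10C)^JR^{-(t-T-\sigma t)}\le R^{C'-(1-\sigma)t},
$$
where $C'\ge1$ depends only on $C$. We require $(1-\sigma-s)T\ge C'+2$.

An interval $U$ of length at most $R^{-t}$ meets the descendants of at most one point of level $t$. Hence $\mu(U)\le|U|^s/R$ when $R^{-t-1}<|U|\le R^{-t}$ with $T\le t\le J$. The same bound holds for shorter $U$, because $\mu$ is uniform on each final interval. If $|U|>R^{-T}$, the two cells that $U$ may cover only partly have total mass at most $R^{2-T}\le|U|^s/R$. This proves \eqref{e3.3}. \qed

\section{Proof of Theorem \ref{t1} and Corollary \ref{c2}}\label{s6}

We use the lattices
\begin{align*}
\Lambda(Q,\delta)&:=\{(\bm a/Q,\,(\bm a\bm A-\bm b)/\delta):\bm a\in\Z^{\ell+1},\ \bm b\in\Z^m\},\\
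\Lambda(Q,\delta)^*&\phantom{:}=\{(Q(\bm k+\bm j\bm A^\intercal),\,-\delta\bm j):\bm k\in\Z^{\ell+1},\ \bm j\in\Z^m\}.
\end{align*}
Let $\cN^*(X,Y)$ be the number of points of $\Lambda(Q,\delta)^*$ with $|P|\le X$ and $|P'|\le Y$. For $\delta<1/2$, Lemma \ref{l1} gives
\begin{equation}\label{e6.1}
\cN(Q/X,\delta)\asymp(Q/X)^{\ell+1}\delta^m\cN^*(X,1).
\end{equation}
So, up to a constant factor, \eqref{e1.3} is equivalent to
\begin{equation}\label{e6.2}
\cN^*(X,1)\ll Q^\eta X^{1+\sigma}\cN^*(1,1)\qquad(1\le X\le Q^{1+\tau}).
\end{equation}

We first treat curves. Let $\gamma=(1,\bm f)$ satisfy \eqref{e2.1}, and put
$$
\bm\xi(x)=(\bm f(x),\gamma(x)\bm A),\qquad\Omega=\{x\in[0,1]:\bm\xi(x)\in\mathscr W_n(\tau)\}.
$$
The next two subsections show that
\begin{equation}\label{e6.3}
\min\{1-\dim\Omega,\tfrac14\}=\min\{\kappa_\HH(\tau),\tfrac14\}.
\end{equation}

\subsection{The upper bound for curves}
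Suppose that $\dim\Omega>1-\sigma$ with $0<\sigma<1/4$. We show that $\sigma$ is admissible. Fix a small $\eta>0$. For each large $J$ define $Q$, $\delta$ and $\Lambda$ by
$$
Q^{1+\tau-\eta}=R^J,\qquad\delta=Q^{-\tau+\eta},\qquad\Lambda=\Lambda(Q,\delta).
$$
Let $\Omega_J$ be the set of $x\in[0,1]$ such that $\|q\bm\xi(x)\|\le Q^{-\tau+\eta/2}$ for some integer $q\in[Q/4,Q/2]$. Consecutive values of $Q$ have ratio $Q^{o(1)}$. By taking multiples of denominators, we see that every point of $\Omega$ lies in infinitely many $\Omega_J$. If $x\in\Omega_J$, the integer point nearest to $q\gamma(x)$ gives a vector $v\in\cF_x(0,J,J)$ with $v_0(x)>1/5$.

Suppose that \eqref{e1.2} fails for some $\bm u$ with $|\bm u|=1$. Then $|\bm u\cdot\gamma(x)|\ll Q^{-\eta}$ on $\Omega_J$. By \eqref{e2.1}, at each point one of the derivatives of $\bm u\cdot\gamma$ of order at most $\ell$ is $\gg1$ in absolute value. So $\Omega_J$ is covered by $O(1)$ intervals of length $O(Q^{-\eta/\ell})$. The points that lie in infinitely many such $\Omega_J$ form a set of dimension $0$.

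By Theorem \ref{t4}(b), every $x$ outside a set of dimension at most $1-\sigma$ satisfies $N_x(t)\le\sigma t+\eta J$ for all large $J$ and all integers $t\in[0,J]$.

Choose $x\in\Omega$ outside both exceptional sets. For infinitely many $J$, \eqref{e1.2} holds and Theorem \ref{t6}(a) applies with $E=\eta J$. It gives \eqref{e6.2} with $O(\eta)$ in place of $\eta$. As $\eta$ is arbitrary, $\sigma$ is admissible.

\subsection{The lower bound for curves}
Suppose that $\kappa_\HH(\tau)<\sigma<1/4$ and $0<s<1-\sigma$. Then $\sigma$ is admissible, and we show that $\dim\Omega\ge s$. Take a small $\eta>0$ and a pair $(Q,\delta)$ as in the definition of admissibility, with $Q$ large. Put $Y=Q^{-4\eta}$, and let $c>0$ be a small constant.

Let $(P,P')\in\Lambda(Q,\delta)^*$ have $|P|\le c$ and $|P'|\le Y$. Its inner product with any point of $\Lambda(Q,\delta)$ in $[-1,1]^{n+1}$ is an integer of modulus less than $1$, hence zero. By \eqref{e1.2}, $Q^{-\eta}|P|\ll Y$. Thus
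\begin{equation}\label{e6.4}
|P|\le c,\ |P'|\le Y\quad\Longrightarrow\quad|P|\ll Q^{-3\eta}.
\end{equation}
For $X\ge1$, Lemma \ref{l1}(iv) gives $\cN^*(X,Y)\cN^*(1,1)\ll\cN^*(1,Y)\cN^*(X,1)$. So by \eqref{e6.2},
\begin{equation}\label{e6.5}
\cN^*(X,Y)\ll Q^\eta X^{1+\sigma}\cN^*(c,Y)\qquad(c\le X\le Q^{1+\tau}).
\end{equation}

Let $J$ be the largest integer with $R^J\le Q^{1+\tau}$. Then $R=Q^{o(1)}$ and $R^J=Q^{1+\tau-o(1)}$. Take
$$
\Lambda=\Lambda\big(Q^{1+2\eta},\,\delta Y^{-1}R^{-2K}\big).
$$
For this lattice $R^{D(r)}=\cN^*(R^rQ^{-2\eta},Y)$. By \eqref{e6.4}, condition \eqref{e3.1} holds, and $R^{D(r)}=\cN^*(c,Y)$ whenever $1\le R^r\le cQ^{2\eta}$. For the larger $r\le J$, \eqref{e6.5} gives $R^{D(r)-D(0)}\ll Q^{-\eta}R^{(1+\sigma)r}$. So \eqref{e3.2} holds too, and Theorem \ref{t7} applies.

If $x$ satisfies \eqref{e3.4}, then the first coordinate $a_0$ of the integer vector $Q^{1+2\eta}v$ satisfies
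\begin{equation}\label{e6.6}
Q\le a_0\le Q^{1+3\eta},\qquad\|a_0\bm\xi(x)\|\le Q^{-\tau+6\eta}.
\end{equation}

We now iterate, along a sequence $\eta_i\to0$. Let $\nu_0$ be Lebesgue measure on $[0,1]$. Suppose that $\nu_i$ is a finite convex combination of normalized Lebesgue measures on closed intervals $I$. Use the above with $\eta=\eta_i$, and with $Q$ so large that $R\ge2^{i+1}$ and $|I|\ge1/R$ for each $I$. Replacing each of these measures by the one from Theorem \ref{t7}, we obtain $\nu_{i+1}$. By \eqref{e3.3},
$$
\nu_{i+1}(U)\le\nu_i(U)+2^{-i-1}|U|^s
$$
for every interval $U$. Hence a weak limit $\nu$ of these measures satisfies $\nu(U)\le2|U|^s$. The supports are nested, and by \eqref{e6.6} their intersection lies in $\Omega$. The mass distribution principle gives $\dim\Omega\ge s$. This completes the proof of \eqref{e6.3}.

\subsection{From curves to manifolds}\label{s6.3}
We write a chart of $\M$ as $\bm\xi(\bm u)=(\bm f(\bm u),\gamma(\bm u)\bm A)$ with $\gamma=(1,\bm f)$.

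\begin{lem}\label{l2}
Outside a set of dimension at most $d-1$, the manifold $\M$ is covered by countably many charts on balls $B\subset\R^d$ with the following property. For every direction $\bm e$ in a non-empty open set, the vectors $\gamma,\partial_{\bm e}\gamma,\dots,\partial_{\bm e}^\ell\gamma$ are linearly independent throughout $B$.
\end{lem}

\begin{proof}
Take an analytic chart on a ball. Since $\M$ is connected and analytic, the values of $\gamma$ span $\R^{\ell+1}$. Choose a polynomial arc $\bm c$ in the ball that passes very close to $\ell+1$ points at which these values form a basis. The components of $\gamma\circ\bm c$ are linearly independent analytic functions. So their Wronskian is non-zero at some parameter, say $0$, and in particular $\bm c'(0)\ne0$.

The Wronskian of $t\mapsto\gamma(\bm u+\bm c(t)-\bm c(0))$ at $t=0$ is therefore a non-zero analytic function of $\bm u$. Its zero set has dimension at most $d-1$. Near any other $\bm u$ use the coordinates $(t,\bm z)\mapsto\bm u+\bm c(t)-\bm c(0)+\bm z$, where $\bm z\perp\bm c'(0)$. The required independence holds at the origin in the direction of $t$, and hence at all nearby points and directions.
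\end{proof}

We use two slicing theorems for a Borel set $S\subset\R^d$ and $0<s<1$ \cite[Theorems 7.7 and 10.10]{Ma}.
\begin{enumerate}[(i)]
\item If a set of parallel lines of positive measure meet $S$ in dimension at least $s$, then $\dim S\ge d-1+s$.
\item If $\dim S>d-1+s$, then in almost every direction some line meets $S$ in dimension greater than $s$.
\end{enumerate}
In a chart of Lemma \ref{l2}, every chord in one of the distinguished directions is a countable union of arcs to which \eqref{e6.3} applies. Theorem \ref{t1} now follows from (i) and (ii). \qed

\subsection{Proof of Corollary \ref{c2}}
Put $\sigma_0=(n\tau-1)/(\tau+1)$, so that $\sigma_0<1/4$ exactly when $\tau<5/(4n-1)$. The hypotheses persist when $\tau$ is increased slightly. By Theorem \ref{t1} it is therefore enough to show that $\kappa_\HH(\tau)=\sigma_0$.

Take $\delta=Q^{-\tau}$, $1\le X\le Q^{1+\tau}$ and $\lambda=X^{\tau/(1+\tau)}$. Fix $\omega$ with $\omega(\bm A)<\omega<1/\tau$. Consider a point of $\Lambda(Q,\delta)^*$ with $|P'|\le1/\lambda$. If $\bm j\ne0$, then $|\bm j|\le Q^\tau/\lambda$, and so
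$$
|P|\gg Q|\bm j|^{-1/\tau}\ge\lambda^{1/\tau}=X/\lambda.
$$
If $\bm j=0$ and $\bm k\ne0$, then $|P|\ge Q\ge X/\lambda$. So $\cN^*(X/\lambda,1/\lambda)\ll1$, and Lemma \ref{l1}(i) gives
$$
\cN^*(X,1)\ll\lambda^{n+1}=X^{1+\sigma_0}.
$$
Hence \eqref{e1.3} holds with $\sigma=\sigma_0$ for every $\eta>0$ and all large $Q$.

Non-zero dual points with $|P'|\ll1$ have $|P|\gg Q^{1-\tau\omega}$. Thus any fixed ball contains no non-zero dual point once $Q$ is large. By Lemma \ref{l1}(iii), the covering radius of $\Lambda(Q,\delta)$ tends to $0$, which gives \eqref{e1.2}. So $\sigma_0$ is admissible.

Conversely, \eqref{e6.1} and Lemma \ref{l1}(i) show that $\cN(Q,\delta)\ll Q^{\ell+1-m\tau+m\eta}$ whenever $\delta\le Q^{-\tau+\eta}$. Take $\rho=Q^{-1-\tau}$ in \eqref{e1.3}, where the left side is at least $1$, and let $\eta\to0$. We find that every admissible $\sigma$ is at least $\sigma_0$. \qed

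\section{Proof of Theorem \ref{t3}}\label{s7}

Choose $\tau'>\frac{d+1-s}{n-d+s}$ with $\tau'\omega(\bm A)<1$. Replacing $\psi(q)$ by $\max(\psi(q),q^{-\tau'})$ preserves the hypotheses, so we assume $\psi(q)\ge q^{-\tau'}$. Since $s>d-1$, it suffices to work on a closed ball $B_0$ inside a chart of Lemma \ref{l2}.

Let $Q$ run over the large powers of $2$, and put
$$
\delta=c_0\psi(Q),\qquad\varepsilon=\delta/Q,\qquad\Lambda_Q=\Lambda(Q,\delta),
$$
where $c_0$ is large in terms of $\bm A$. By the choice of $\tau'$ there is $c_1>0$ such that
\begin{equation}\label{e7.1}
|P|>Q^{c_1}\quad\text{for all non-zero }(P,P')\in\Lambda_Q^*\text{ with }|P'|\le1.
\end{equation}
Let $\Omega_Q$ be the set of $\bm u\in B_0$ for which there are $(v,v')\in\Lambda_Q$ and $q\in[1,2]$ with
\begin{equation}\label{e7.2}
|v'|\le1,\qquad|v-q\gamma(\bm u)|\le\varepsilon.
\end{equation}
If $\bm\xi(\bm u)\in\mathscr S_n(\psi)$, then $\bm u$ lies in infinitely many $\Omega_Q$.

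Fix $\sigma$ with $d-s<\sigma<1/4$ and a small $\eta>0$, and put $Z=Q^\eta$. Call $\bm u$ \emph{resonant} for $Q$ if some non-zero $(P,P')\in\Lambda_Q^*$ satisfies
$$
|P'|\le1,\quad|P|\le1/\varepsilon,\quad|P\cdot\gamma(\bm u)|\le Z,\quad|\nabla(P\cdot\gamma)(\bm u)|\le Z|P|^{1/2}.
$$
Let $\mathcal G_Q$ be the set of non-resonant points of $B_0$.

\subsection{The resonant points}
We show that
\begin{equation}\label{e7.3}
\dim\limsup_Q\,(\Omega_Q\setminus\mathcal G_Q)\le d-\sigma<s.
\end{equation}
By the slicing theorem (ii) of \S\ref{s6.3}, it suffices to prove the bound $1-\sigma$ on each arc of a chord in a distinguished direction.

On such an arc take $\Lambda=\Lambda(4Q,\delta)$ and $J=\lfloor\sqrt{\log_2(1/\varepsilon)}\rfloor-1$. Then $R^{J+2}\le1/\varepsilon\le R^{J+5}$, and each $J$ arises from $O(J)$ values of $Q$. By Theorem \ref{t4}(b), every $x$ outside a set of dimension at most $1-\sigma$ satisfies $N_x(t)\le\sigma t+\eta J$ for all large $Q$ and all integers $t\in[0,J]$.

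Suppose that such a point lies in $\Omega_Q\setminus\mathcal G_Q$ with $Q$ large. Then Theorem \ref{t6}(b) applies with $E=3\eta J$. It shows that the vector causing the resonance has $|P|\le Q^{O(\eta)}$, with a constant depending only on $n,\sigma,\tau'$. For small $\eta$ this contradicts \eqref{e7.1}. So \eqref{e7.3} holds.

\subsection{The non-resonant points}
Let $S_0$ be the set of points of $\Lambda_Q$ that satisfy \eqref{e7.2} for some $\bm u\in\mathcal G_Q$ and $q\in[1,2]$. We claim that
\begin{equation}\label{e7.4}
\#S_0\ll Q^{d+1}\delta^{n-d}.
\end{equation}

Fix an integer $M>(1+\tau')/\eta$. Let $\varepsilon=\rho_0<\dots<\rho_M$ be a geometric progression whose last term is a small constant. Its ratio is at most $Z$. For $1\le i\le M$ let $S_i$ be the set of $(v,v')\in\Lambda_Q$ such that
$$
|v'|\le C_i,\qquad|v-q\gamma(\bm u)|\le C_i\rho_i
$$
for some $q\in[1-\frac i{2M},2+\frac i{2M}]$ and some $\bm u$ within $C_i\rho_i^{1/2}$ of $\mathcal G_Q$. The constants $C_i$ are chosen successively. Then $\rho_M$ is chosen so small that all points considered remain in the chart. We show that for $0\le i<M$,
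\begin{equation}\label{e7.5}
(\rho_{i+1}/\rho_i)^{\ell-d}\,\#S_i\ll\#S_{i+1}.
\end{equation}

Write $\rho=\rho_i$. Choose a maximal $\rho^{1/2}$-separated subset of $\mathcal G_Q$. Assign to each point of $S_i$ an element $\bm g$ of this subset with $|\bm u-\bm g|\ll\rho^{1/2}$. Let $T_{\bm g}$ be the span of $\gamma(\bm g),\partial_1\gamma(\bm g),\dots,\partial_d\gamma(\bm g)$. In $T_{\bm g}^\perp$ choose a $\rho$-separated set of $\gg(\rho_{i+1}/\rho)^{\ell-d}$ vectors $z$ of length at most $\rho_{i+1}$. Consider the convex body
$$
B_{\bm g}=\Big\{\Big(\alpha\gamma(\bm g)+\sum_k\beta_k\partial_k\gamma(\bm g)+e,\ e'\Big):|\alpha|\le\tfrac1Z,\ |\beta_k|\le\rho^{1/2},\ |e|\le\rho,\ |e'|\le1\Big\}.
$$
A point of $\Lambda_Q^*\cap B_{\bm g}^\circ$ satisfies
$$
|P'|\le1,\quad|P|\le1/\varepsilon,\quad|P\cdot\gamma(\bm g)|\le Z,\quad|\nabla(P\cdot\gamma)(\bm g)|\le\rho^{-1/2}.
$$
Since $\bm g$ is not resonant, $|P|\le Z^{-2}\rho^{-1}$, and so $|P\cdot z|\le1$. By Lemma \ref{l1}(iii) we can fix a point $\lambda(\bm g,z)\in\Lambda_Q$ in $(z,0)+CB_{\bm g}$.

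Add $\lambda(\bm g,z)$ to a point of $S_i$ assigned to $\bm g$. By Taylor's formula, the component of the sum in $\R^{\ell+1}$ is
$$
\tilde q\,\gamma(\tilde{\bm u})+z+O(\rho),\qquad|\tilde q-q|\ll1/Z,\quad|\tilde{\bm u}-\bm g|\ll\rho^{1/2}.
$$
So the sum lies in $S_{i+1}$ if $C_{i+1}$ is large enough. This component is also $\tilde q\gamma(\bm g)+z+O(\rho^{1/2})$, and $z$ is normal to the cone $\{q\gamma(\bm u)\}$ at $\tilde q\gamma(\bm g)$. As $\rho_M$ is small, the tubular neighbourhood theorem shows that the sum determines $\bm g$ up to $O(1)$ choices. Given $\bm g$, the projection to $T_{\bm g}^\perp$ is $z+O(\rho)$, which leaves $O(1)$ choices for $z$. Finally $\bm g$, $z$ and the sum determine the original point. This proves \eqref{e7.5}.

By Lemma \ref{l1} and \eqref{e7.1}, $\#S_M\ll Q^{\ell+1}\delta^m$. Multiplying the $M$ inequalities \eqref{e7.5} gives $\#S_0\ll\varepsilon^{\ell-d}Q^{\ell+1}\delta^m$, which is \eqref{e7.4}.

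Each lattice point satisfies \eqref{e7.2} only for $\bm u$ in a set of diameter $O(\varepsilon)$. Thus $\Omega_Q\cap\mathcal G_Q$ is covered by $O(Q^{d+1}\delta^{n-d})$ such sets. Since $\psi$ is non-increasing,
$$
\sum_QQ^{d+1}\delta^{n-d}\varepsilon^s\ll\sum_QQ^{d+1-s}\psi(Q)^{n-d+s}\ll\sum_{q\ge1}\psi(q)^{n-d+s}q^{d-s}<\infty.
$$
By the Hausdorff--Cantelli lemma, $\limsup_Q(\Omega_Q\cap\mathcal G_Q)$ has $\mathcal H^s$-measure zero. Together with \eqref{e7.3} this proves Theorem \ref{t3}. \qed

\end{document}
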